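# SELBERG'S THEOREM FOR LINEAR COMBINATIONS OF ARBITRARILY MANY DIRICHLET $L$-FUNCTIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $F$ be a non-zero real linear combination of Dirichlet $L$-functions of conductor $q$, normalised to share one functional equation. We prove that $F$ has $\gg_\varepsilon T\log T$ zeros on the critical line up to height $T$, provided that $T\ge q^{2+\varepsilon}$ and $T\ge T_0(\varepsilon)$. The bound is uniform in the coefficients and in the number of terms, which may be almost as large as $\sqrt T$. We also show that Montgomery's conjecture fails in this range: for a typical signed sum of a few more than $(\log T)^2$ such functions, the proportion of zeros on the line tends to $1/\sqrt3$.

## 1. Introduction

### 1.1. Critical zeros of a single $L$-function and the role of the Euler product

In 1942 Selberg [20] showed that $\zeta(s)$ has $\gg U\log T$ zeros on the critical line with ordinates in $[T,T+U]$, for $T^{1/2+\varepsilon}\le U\le T$. Levinson [17] later placed one third of the zeros on the line, and Conrey [5] two fifths. In 2026 the proportion was raised above two thirds by an argument found by Claude; see Alpöge and Furman [1], and Lamzouri [15] for another proof. These methods also apply to a fixed Dirichlet $L$-function. All of them use the Euler product, either to build a mollifier or through the explicit formula.

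### 1.2. The case of many $L$-functions

Let $q\ge3$, let $\mathfrak a\in\{0,1\}$, and put $\gamma(s)=(q/\pi)^{s/2}\Gamma((s+\mathfrak a)/2)$. For each primitive character $\chi$ modulo $q$ with $\chi(-1)=(-1)^{\mathfrak a}$, choose $\varepsilon_\chi$ of modulus one so that $\varepsilon_\chi\gamma(s)L(s,\chi)$ is real on the critical line. We study
$$F(s)=\sum_\chi c_\chi\varepsilon_\chi L(s,\chi)=\sum_{n\ge1}\frac{a(n)}{n^s},\tag{1.1}$$
where the $c_\chi$ are real and exactly $N\ge1$ of them are non-zero. With $\vartheta(t)=\arg\gamma(1/2+it)$, the function $Z(t)=e^{i\vartheta(t)}F(1/2+it)$ is real. Let $N(T,F)$ count the zeros with $0<\Im s\le T$, and let $N_0(T,F)$ count those on the critical line.

For $N\ge2$ there is no Euler product. Montgomery nevertheless conjectured that almost all zeros of a fixed $F$ are critical, and Bombieri and Hejhal [4] derived this from the Generalized Riemann Hypothesis and a spacing hypothesis. Unconditionally, after work of Karatsuba [14], Selberg [21] obtained a positive proportion depending on $N$. Dousselin [7] made this explicit, with a proportion $\gg1/(N\log N)$ for large $N$. Lamzouri [16] has recently reached $31\%$ for $N=2$.

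The proofs in [4, 7, 16, 21] rest on the fact that, at most heights, one term of (1.1) is much larger than all the others. This comes from Selberg's central limit theorem. For each pair of characters that theorem saves at most a factor $\sqrt{\log\log T}$ in the measure of the exceptional set, so $T$ has to be doubly exponential in a power of $N$. Our main theorem only asks that $T$ be a power of $q$, and its proof does not use a dominant term.

**Theorem 1.1.** *For every $\varepsilon>0$ there are $c(\varepsilon)>0$ and $T_0(\varepsilon)$ with the following property. Let $F$ be any function of the form (1.1), let $T\ge T_0(\varepsilon)$, and suppose that*
$$T^\varepsilon\big(q^2+\sqrt{qT}\big)\le U\le T.$$
*Then $F(1/2+it)$ has at least $c(\varepsilon)\,U\log T$ distinct zeros of odd order in $T\le t\le T+U$.*

In particular, $N_0(2T,F)-N_0(T,F)\ge cT\log T$ for every $F$ and every $T\ge\max(T_0,q^3)$, with $c$ and $T_0$ absolute. For $q\le T^{o(1)}$ the intervals are as short as in Selberg's theorem for $\zeta(s)$.

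In this range the zeros need not behave like those of the individual $L$-functions.

**Theorem 1.2.** *Let $T\to\infty$, and let $q=q(T)$ be a prime with $q/(\log T)^2\to\infty$ and $\log q=o(\log T)$. Let $F=\sum_\chi\pm\varepsilon_\chi L(s,\chi)$, summed over the $N=(q-3)/2$ even primitive characters. For all but $o(2^N)$ choices of signs,*
$$\frac{N_0(2T,F)-N_0(T,F)}{N(2T,F)-N(T,F)}=\frac1{\sqrt3}+o(1).$$

Thus neither Montgomery's conjecture nor a lower bound of two thirds can hold with the uniformity of Theorem 1.1. The constant $1/\sqrt3$ is familiar from random self-inversive polynomials [3]. Both theorems are unconditional. Our $c(\varepsilon)$ is very small and we have not computed it.

**Remark 1.3.** The exponent $2$ of $q$ cannot be lowered beyond $1$. Let $q$ be a large prime and $T=q^{1+\varepsilon}$. By counting dimensions, there is an $F$ with $\sum c_\chi^2=1$ and $a(n)=0$ for $n\le q/5$. Then $F(s)\ll q^2(q/5)^{-\Re s}$ for $\Re s\ge2$. Stirling's formula and the functional equation give $Z(t)\ll T^{O(1)}(Cq^{\varepsilon/2})^{|\Im t|}$ for $T/2\le\Re t\le3T$ and $|\Im t|\le T$. Some $n<q$ has $|a(n)|\ge1$, and a smooth average of $F(2+it)n^{it}$ shows that $|F(2+it)|\gg q^{-2}$ somewhere on $[T,2T]$. By Jensen's inequality, $Z$ has only $O(\varepsilon T\log T)$ zeros in $[T,2T]$, with an absolute implied constant. We do not know whether a positive constant persists for exponents between $1$ and $2$.

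## 2. Notation and outline of the proof

Until Section 8 we work under the hypotheses of Theorem 1.1, which force $\varepsilon<1/2$. We put
$$\delta=\varepsilon/100,\qquad \mathcal L=\log T,\qquad \ell=\delta\mathcal L,\qquad X=\sqrt{qT/2\pi},$$
so that
$$qT^{1/4}\ll X\le T^{3/4},\qquad U\ge T^{100\delta}\max(q^2,X).\tag{2.1}$$
We normalise $\sum c_\chi^2=1$. Then $|a(n)|\le\sqrt q$ and $\sum_{n\le q}|a(n)|^2=\phi(q)$. Implied constants may depend on $\varepsilon$, but never on $q$ or the $c_\chi$. A quantity is *negligible* if it is $O_C(T^{-C})$ for every $C$.

We write $\widehat f(\lambda)=\int f(t)e^{-i\lambda t}dt$ and call the support of $\widehat f$ the *spectrum* of $f$. Fix a non-zero smooth function $0\le\psi_0\le1$ supported in $(0,1)$, and let $\psi(t)=\psi_0((t-T)/U)$. Since $\vartheta'(t)=\frac12\log(qt/2\pi)+O(1/t)$, repeated integration by parts gives, for $j=1,2$,
$$\int\psi(t)^je^{ij\vartheta(t)-i\lambda t}dt\ll_C\big(T|\lambda-j\log X|\big)^{-C}\qquad\text{if }|\lambda-j\log X|\ge j.\tag{2.2}$$

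Let $\omega(p)=e^{i\theta_p}$ be independent and uniform on the unit circle, and extend $\omega$ multiplicatively to the positive rationals. A *polynomial* is a finite sum $P=\sum_rP_r\,\omega(r)$, and we write $P(t)=\sum_rP_r\,r^{-it}$. Its *height* is the largest value of $mn$ over the reduced fractions $r=m/n$ with $P_r\ne0$. Suppose that $\sum|P_r|\le T^{O(1)}$ and that all these numerators $m$ are at most $UT^{-\delta}$. Then $|\log r|\ge T^\delta/2U$ for $r\ne1$, and so for fixed $j\ge1$
$$\int\psi(t)^jP(t)\,dt=\mathbb E[P]\int\psi(t)^jdt+\text{negligible}.\tag{2.3}$$

For a parameter $y$, define
$$E_\chi=\prod_{p\le y}\Big(1-\frac{\chi(p)\omega(p)}{\sqrt p}\Big)^{-1},\qquad R=\sum_\chi c_\chi^2|E_\chi|^2 .$$
The guiding idea is that $|F|$ should be of size $\sqrt R$ once the small primes are fixed, whether or not one term dominates. Conditioning on the small primes in this way follows Harper [11]. We therefore want a short polynomial close to $R^{-1/2}$, although this function has no multiplicative structure.

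Write $\partial_p=\partial/\partial\theta_p$. A smooth, nowhere vanishing, complex function $h$ of $(\omega(p))_{p\le y}$ is called *$A$-regular* if
$$|\partial_ph|\le Ap^{-1/2}|h|\qquad\text{for all }p\le y.$$
Sums and averages of positive $A$-regular functions are $A$-regular, and the constants add under products and quotients. Each $E_\chi$ is $4$-regular, so $R$ is $8$-regular however many terms it has.

**Theorem 2.1.** *Let $k\ge2$ be even, $A\ge1$ and $\tau>0$. There is $K=K(k,A,\tau)$ with the following property. For every $y\ge2$, every $A$-regular $h$ and every positive $A$-regular $w$, there is a polynomial $\tilde h$ in $(\omega(p))_{p\le y}$, of height at most $y^K$, such that*
$$\mathbb E\big[w|\tilde h-h|^k\big]\le\tau\,\mathbb E\big[w|h|^k\big].$$

Fix a small absolute constant $\tau$. Then fix a large absolute constant $K$ that is admissible for $A=100$ and $k\in\{8,16\}$, and let $y=T^{\delta/2K}$. Apply the theorem with $h=R^{-1/4}$, $w=R^4$ and $k=16$. Our mollifier is $W=|\tilde h|^2$. It is a non-negative polynomial of height at most $T^\delta$, and
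$$\mathbb E[W^2R]\ge\tfrac34,\qquad \mathbb E[(W^2R)^4]\le2.\tag{2.4}$$
By convexity $\mathbb E[R^{-1}]\le\max_\chi\mathbb E|E_\chi|^{-2}\ll\mathcal L$. Hence $|W_r|\le\mathbb E[W]\ll\mathcal L$ and $\sum|W_r|\ll T^{2\delta}$.

We shall count the sign changes of $f$, where
$$f(t)=\psi(t)Z(t)W(t),\qquad G(z)=\frac1\pi\int_0^\infty\widehat f(\lambda)e^{i\lambda z}d\lambda\quad(\Im z\ge0).\tag{2.5}$$
On the real line $\Re G=f$. For an interval $I$, let $G_I$ be the part of this integral with $\lambda\in I$. Put
$$\lambda_0=\log(X/q)-10\ell\in[\mathcal L/6,\mathcal L].$$
Let $m^\flat(\lambda)$ equal $1$ for $\lambda\le\lambda_0-2\ell$, equal $0$ for $\lambda\ge\lambda_0-\ell$, and be linear in between. Let $G^\flat$ be obtained by inserting $m^\flat(\lambda)$ in the integral (2.5).

**Theorem 2.2.** *There is $B=B(\varepsilon)\ge1$ such that, for large $T$, we have $|f|\le U$,*
$$\int|G_{[0,\lambda]}|^2\le BU\,\frac{\lambda+1}{\mathcal L}\quad(0<\lambda\le\lambda_0),\qquad\int|G_{[\mathcal L,\infty)}|^2\le\frac{BU}{\mathcal L},\tag{2.6}$$
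*and*
$$\operatorname{meas}\{t:|G^\flat(t)|>1/B\}\ge U/B.\tag{2.7}$$

**Remark 2.3.** Nothing is claimed about the frequencies between $\lambda_0$ and $\mathcal L$. They come from the $n$ up to about $q$, where orthogonality of characters gives no useful bound. For instance, $|a(1)|$ can be of size $\sqrt N$. So $f$ may have a very large mean square, and we cannot compare $\int|f|$ with $|\int f|$ on short intervals as Selberg does. We use logarithmic means instead.

## 3. How to detect the sign changes

In this section we deduce Theorem 1.1 from Theorem 2.2. Put
$$\mathcal N(H)=\int_{\mathbb R}\log(1+|H(t)|^2)\,dt.$$
The first lemma is a form of the argument principle, in the spirit of Levinson [17] and of the theory of functions with a spectral gap [8].

**Lemma 3.1.** *Let $f$ be any real smooth function supported in an interval of length $U$, with $n$ sign changes. Define $G$ from $f$ as in (2.5). Then for $\eta>0$,*
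$$\mathcal N(G)-\mathcal N(G(\cdot+i\eta))\le2\pi n\eta+6U+\frac{2\eta}U\int|f|.$$

*Proof.* The function $G$ is smooth on the closed upper half-plane, with $G(z)=O(|z|^{-1})$ and $G'(z)=O(|z|^{-2})$ at infinity. Its real part is the Poisson integral of $f$. The function
$$v=\log\max(|1+G|,|1-G|)=\tfrac12\log\big(1+|G|^2+2|\Re G|\big)$$
is subharmonic, is integrable on horizontal lines, and satisfies $|\nabla v|\le|G'|$. Hence $\Psi(\eta)=\int v(t+i\eta)\,dt$ is convex on $[0,\infty)$.

Let $s(t)=\pm1$ be a step function with $n$ jumps such that $sf\ge0$. We have $v(t+i\eta)\ge\log|1+s(t)G(t+i\eta)|$, with equality at $\eta=0$. Fatou's lemma and the Cauchy–Riemann equations give $\Psi'(0+)\ge-\int\alpha'(t)\,dt$, where $\alpha=\arg(1+sG)$. Now $\alpha$ takes values in $(-\pi/2,\pi/2)$, tends to $0$ at $\pm\infty$, and has at most $n$ jumps. So $\Psi'(0+)\ge-\pi n$, and by convexity $\Psi(0)-\Psi(\eta)\le\pi n\eta$.

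Finally, $0\le2v-\log(1+|G|^2)\le2\min(1,|\Re G|)$. Treating separately the points within distance $U$ of the supporting interval, we find
$$\int\min(1,|\Re G(t+i\eta)|)\,dt\le3U+\frac\eta U\int|f|.\qquad\square$$

**Lemma 3.2.** *Let $H\in L^2(\mathbb R)$ have spectrum in $[\alpha,\beta]$. Let $\eta,\mu,m>0$ and $\Lambda=1+(\beta-\alpha)\eta/\mu$. Then*
$$\mathcal N\big(e^{\alpha\eta}H(\cdot+i\eta)\big)\le\mathcal N(H),\tag{3.1}$$
$$\operatorname{meas}\{|H(t+i\eta)|>me^{\mu-\alpha\eta}\}\le\Lambda\operatorname{meas}\{|H(t)|>m\},\tag{3.2}$$
$$\operatorname{meas}\{|H(t)|>me^{\mu+\beta\eta}\}\le\Lambda\operatorname{meas}\{|H(t+i\eta)|>m\}.\tag{3.3}$$

*Proof.* The function $e^{-i\alpha z}H(z)$ is bounded for $\Im z\ge0$, and $e^{-i\beta z}H(z)$ is bounded for $\Im z\le\eta$. A bounded subharmonic function in a half-plane is at most the Poisson integral of its boundary values. This gives (3.1), and also, for every $b>0$,
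$$\int\log^+\big(be^{\alpha\eta}|H(t+i\eta)|\big)dt\le\int\log^+\big(b|H(t)|\big)dt\le\int\log^+\big(be^{\beta\eta}|H(t+i\eta)|\big)dt.$$
For $x\ge0$ and $\nu>0$ we have $\nu\mathbf 1_{x>e^\nu}\le\log^+x-\log^+(xe^{-\nu})\le\nu\mathbf 1_{x>1}$. Use the lower bound with $x=e^{\alpha\eta}|H(t+i\eta)|/m$ and $\nu=\mu$. It shows that $\mu$ times the left side of (3.2) is at most
$$\int\Big(\log^+\frac{|H(t)|}m-\log^+\frac{|H(t)|e^{-\Lambda\mu}}m\Big)dt\le\Lambda\mu\operatorname{meas}\{|H|>m\}.$$
For (3.3), apply (3.2) to $z\mapsto H(i\eta-z)$. $\square$

We can now show that the uncontrolled frequencies do not cancel the controlled ones.

**Lemma 3.3.** *Let $H=G_{[0,\mathcal L]}$. There is $c_0=c_0(\varepsilon)>0$ such that $\operatorname{meas}\{|H|>c_0\}\ge c_0U$.*

*Proof.* Write $H=H_0+H_1$ with $H_0=G_{[\lambda_0,\mathcal L]}$ and $H_1=G_{[0,\lambda_0]}$. By (2.6), $\int|G^\flat|^2\le\int|H_1|^2\le2BU$. Let $\mu$ be large and put $\rho=e^{-3\mu/\delta}/8B$.

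As a function of $\lambda/\mathcal L$, the multiplier $m^\flat$ has Lipschitz constant $1/\delta$. By Fejér's theorem, it is within $\rho^2$ on $[0,\mathcal L]$ of a sum $\sum_{|j|\le J}m_je^{ij\lambda/\mathcal L}$ with $|m_j|\le1$ and $J=J(\delta,\rho)$. Let $\mathcal T$ be the operator $\mathcal TH(t)=\sum m_jH(t+j/\mathcal L)$, and put
$$\Delta=\mathcal TH_0+G^\flat=\mathcal TH+(G^\flat-\mathcal TH_1).$$
By Plancherel's theorem, $\int|G^\flat-\mathcal TH_1|^2\le2B\rho^4U$.

Suppose that the lemma fails for $c_0=\rho^2/(2J+1)$. Then $|\mathcal TH|\le\rho$ outside a set of measure $\rho^2U$, and therefore
$$\operatorname{meas}\{|\Delta|>2\rho\}\le3B\rho^2U.\tag{3.4}$$

Take $\eta=3\mu/\ell$ in Lemma 3.2, so that $\Lambda\le4/\delta$ for spectra inside $[0,\mathcal L]$. The spectrum of $G^\flat$ lies in $[0,\lambda_0-\ell]$. So (2.7) and (3.3) give
$$U/B\le(4/\delta)\operatorname{meas}\big\{|G^\flat(t+i\eta)|>e^{2\mu-\lambda_0\eta}/B\big\}.$$
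On the last set, either $|\Delta(t+i\eta)|$ or $|\mathcal TH_0(t+i\eta)|$ exceeds $e^{2\mu-\lambda_0\eta}/2B$. Apply (3.2) to $\Delta$ with $\alpha=0$, and to $\mathcal TH_0$ with $\alpha=\lambda_0$. We obtain
$$U/B\le(4/\delta)^2\Big(\operatorname{meas}\{|\Delta|>e^{-3\mu/\delta}/2B\}+\operatorname{meas}\{|\mathcal TH_0|>e^\mu/2B\}\Big).$$
Since $\mathcal TH_0=\Delta-G^\flat$, the bound (3.4) and Chebyshev's inequality show that the bracket is at most $(6B\rho^2+32B^3e^{-2\mu})U$. This is a contradiction if $\mu$ is large in terms of $B$ and $\delta$. $\square$

*Proof (of Theorem 1.1).* Let $n$ be the number of sign changes of $f$. Since $\psi W\ge0$, the function $Z$ has at least $n$ zeros of odd order in $[T,T+U]$.

Let $M$ be a large constant, and put $\beta=\mathcal L/(4BM^2)$, $H_2=G_{[\beta,\mathcal L]}$ and $\Gamma=G-H_2$. For large $T$, (2.6) gives $\int|\Gamma|^2\le U/M^2$, and the same bound holds on every line $\Im z=\eta>0$. By Lemma 3.3 and Chebyshev's inequality, $|H_2|>c_0/2$ on a set of measure at least $c_0U/2$, provided that $M$ is large.

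Take $\eta=\beta^{-1}\log 2M$. The inequality $1+|a+b|^2\le(1+2|a|^2)(1+2|b|^2)$ and (3.1) give
$$\mathcal N(MH_2)\le\mathcal N(\sqrt2MG)+2U,\qquad\mathcal N\big(\sqrt2MG(\cdot+i\eta)\big)\le\mathcal N(H_2)+4U.$$
Apply Lemma 3.1 to $\sqrt2Mf$. As $\int|f|\le U^2$, and $M\eta\le1$ for large $T$, we get
$$2\pi n\eta+15U\ge\int\log\frac{1+M^2|H_2|^2}{1+|H_2|^2}\,dt\ge\frac{c_0U}2\log\frac{4+M^2c_0^2}{4+c_0^2}.$$
Choose $M=M(\varepsilon)$ so that the right side is at least $16U$. Then $n\ge U/(2\pi\eta)\gg U\mathcal L$. $\square$

## 4. Preliminary results

Fix a smooth even function $\kappa\ge0$ of integral $1$, supported in $[-1,1]$, and put $V(x)=\int_x^\infty\kappa$. Fix also a smooth $v_1$, supported in $[-3,3]$ and equal to $1$ on $[-2,2]$. With $x_n=\ell^{-1}\log(n/X)$, define
$$D=\sum_n\frac{a(n)}{\sqrt n}V(x_n)\,\omega(n),\qquad D_u=\sum_n\frac{a(n)}{\sqrt n}v_1(x_n)e^{-iux_n}\omega(n).$$

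**Lemma 4.1.** *For $T/2\le t\le3T$ we have $Z(t)=2\Re\big(e^{i\vartheta(t)}D(t)\big)+g(t)$, where for every $C$*
$$g(t)\ll_C\frac1\ell\int|D_u(t)|\frac{du}{(1+|u|)^C}+T^{-C}.$$

*Proof.* Let $s=1/2+it$, $\tilde\kappa(z)=\int\kappa(x)e^{xz}dx$ and $\xi(z)=e^{z^2}X^{-z}\gamma(s+z)/\gamma(s)$. The approximate functional equation [13, Theorem 5.3], with the even test function $e^{z^2}\tilde\kappa(\ell z)$, reads
$$Z(t)=2\Re\Big(e^{i\vartheta(t)}\sum_n\frac{a(n)}{n^s}\,\frac1{2\pi i}\int_{(2)}\Big(\frac Xn\Big)^z\tilde\kappa(\ell z)\,\xi(z)\frac{dz}z\Big).$$
If $\xi$ is replaced by $1$, the inner integral becomes $V(x_n)$. The difference involves $(\xi(z)-1)/z$. This function is regular at $0$, and by Stirling's formula it is $O_C(1)$ on the line $\Re z=C$ for each integer $C$.

For $x_n>2$ we move the contour far to the right, and for $x_n<-2$ far to the left. The poles of $\gamma(s+z)$ contribute $O(e^{-T})$, because of the factor $e^{z^2}$. These terms are therefore negligible in total, and we may insert the factor $v_1(x_n)$. We then take $z=iu/\ell$ and use the rapid decay of $\tilde\kappa(iu)$. $\square$

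For a function $h$ of $\omega$, let $h^{(u)}$ be the result of replacing each $\omega(p)$ by $\omega(p)p^{-iu}$. For $c_\chi\ne0$ put $\pi_\chi=c_\chi^2|E_\chi|^2/R$. These functions are $16$-regular and their sum is $1$.

**Lemma 4.2.** *There is an absolute $C$ such that $\mathbb E[R\,(W^{(u)})^2]\ll(1+|u|\mathcal L)^C$ for all real $u$.*

*Proof.* By rotation invariance and (2.4), it suffices to bound $\mathbb E[(R^{(u)}/R)^2]$. By convexity,
$$(R^{(u)}/R)^2\le\sum_\chi\pi_\chi\big|E_\chi^{(u)}/E_\chi\big|^4.$$
Here $|E_\chi^{(u)}/E_\chi|^4=\prod_pe^{g_p}$, where $g_p$ depends only on $\omega(p)$, has mean zero, and is $O(p^{-1/2}\beta_p)$ with $\beta_p=\min(1,|u|\log p)$.

Let $\mathbb E_p$ be the average over $\omega(p)$. If $h$ is positive and $16$-regular, then $h=(1+O(p^{-1/2}))\mathbb E_ph$. Hence $\mathbb E_p[he^{g_p}]\le(1+O(\beta_p/p))\mathbb E_ph$, and $\mathbb E_ph$ is again $16$-regular. Integrating one prime at a time, we get
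$$\mathbb E\big[\pi_\chi|E_\chi^{(u)}/E_\chi|^4\big]\le\mathbb E[\pi_\chi]\exp\Big(O\Big(\sum_{p\le y}\frac{\beta_p}p\Big)\Big).$$
By Mertens' estimates the sum is $\ll1+\log(1+|u|\log y)$. It remains to sum over $\chi$. $\square$

Let $\mathcal M$ be the set of integers in $(qT^{15\delta},qT^{16\delta}]$ with no prime factor $\le y$, and put
$$\varpi=\frac{\phi(q)}q\prod_{p\le y,\ p\nmid q}\Big(1-\frac1p\Big),\qquad\Theta=\ell\varpi.$$
Since $q$ has $O(1)$ prime factors above $y$, we have $\varpi\asymp1/\mathcal L$ and $\Theta\asymp1$.

**Lemma 4.3.** *For any complex numbers $z_\chi$,*
$$\frac\Theta2\sum_\chi|z_\chi|^2\le\sum_{m\in\mathcal M}\frac1m\Big|\sum_\chi z_\chi\chi(m)\Big|^2\le2\Theta\sum_\chi|z_\chi|^2.$$

*Proof.* Let $(b,q)=1$ and $x\ge qT^{15\delta}$. Apply the fundamental lemma of the sieve [13, Lemma 6.3] with level $y^K$. The number of $m\le x$ with $m\equiv b\pmod q$ and no prime factor $\le y$ is $(1+O(e^{-K}))\,x\varpi/\phi(q)$. By partial summation, the sum of $1/m$ over the $m\in\mathcal M$ in this class lies between $\Theta/2\phi(q)$ and $2\Theta/\phi(q)$. Orthogonality of characters finishes the proof. $\square$

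## 5. Interlude: polynomial approximation on the infinite torus

We now prove Theorem 2.1. The primes are split into blocks, with a larger degree allowed for smaller primes, as in Radziwiłł and Soundararajan [19]. In each block we continue a smoothing operator to complex parameters, and truncate its Taylor series after a conformal map. This device is adapted from Mendel and Naor [18] and Eskenazis and Ivanisvili [9] on the discrete cube, and from Barvinok's interpolation method [2]. The additional difficulty here is the weight $w$, which is far from constant.

*Proof (of Theorem 2.1).* Constants in this proof depend only on $k$ and $A$. We write $\|\cdot\|$ for the norm of $L^k(w)$ and for the associated operator norm.

For $j\ge1$, let $\mathcal P_j$ be the set of primes in $(y^{2^{-j}},y^{2^{1-j}}]$, so that $\sum_{p\in\mathcal P_j}1/p\ll1$. Let $m\ge2$ be a large integer, and put $m_j=mj^2$ and $\sigma_j=1/m_j$. For $p\in\mathcal P_j$, let $J_p$ be convolution in $\theta_p$ with the Fejér kernel, which multiplies $\omega(p)^n$ by $\max(0,1-|n|/m_j)$. For $z\in\mathbb C$ define the commuting operators
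$$\mathsf T_p(z)=\mathbb E_p+z(J_p-\mathbb E_p),\qquad\mathsf S_j(z)=\prod_{p\in\mathcal P_j}\mathsf T_p(z),\qquad S_j=\mathsf S_j(1-\sigma_j).$$

*Step 1: smoothing changes $h$ very little.* We claim that any product $S$ of distinct $S_j$ satisfies
$$\|Sh-h\|^k\ll m^{-1}\|h\|^k.\tag{5.1}$$
The operator $\mathsf T_p(1-\sigma_j)$ averages over a random rotation of $\omega(p)$, through a symmetric angle $\theta\in[-\pi,\pi]$ with $\mathbb E\theta^2\ll\sigma_j$. Let $\omega'$ be obtained from $\omega$ by performing, independently, the rotations that occur in $S$. By Jensen's inequality, the left side of (5.1) is at most $\mathbb E[w(\omega)|h(\omega')-h(\omega)|^k]$.

Since $k$ is even, this expands into terms $\mathbb E[g_1\,Sg_2]$ whose coefficients sum to zero. In each term $g_1$ and $g_2$ are $O(1)$-regular and $g_1g_2=w|h|^k$. It is therefore enough to prove that
$$\mathbb E[g_1\,Sg_2]=\mathbb E[g_1g_2]+O\big(m^{-1}\mathbb E|g_1g_2|\big).\tag{5.2}$$

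Apply the factors of $S$ one prime at a time. Let $g$ and $g^*$ be the images of $g_2$ and $|g_2|$ just before the prime $p\in\mathcal P_j$ is treated. Then $g^*$ is $O(1)$-regular and $|\partial_pg|\ll p^{-1/2}g^*$. If only $\omega(p)$ is rotated, the pair $(\omega,\omega')$ is exchangeable, and so
$$\mathbb E\big[g_1\cdot(g-\mathsf T_p(1-\sigma_j)g)\big]=\tfrac12\mathbb E\big[(g_1(\omega')-g_1(\omega))(g(\omega')-g(\omega))\big]\ll\frac{\sigma_j}p\,\mathbb E\big[|g_1|g^*\big].$$
The same estimate holds with $|g_1|$ and $g^*$ in place of $g_1$ and $g$. Since $\sum_j\sum_{p\in\mathcal P_j}\sigma_j/p\ll1/m$, the quantity $\mathbb E[|g_1|g^*]$ stays $\ll\mathbb E|g_1g_2|$ throughout. Summing over $p$ gives (5.2).

*Step 2: complex parameters.* Let $z_0=z_0(k)\le1/2$ be small. Let $\Omega_j$ be the convex hull of the disc $|z|\le z_0$ and the point $1-\sigma_j/2$. We claim that
$$\|\mathsf S_j(z)\|\le e^{O(m_j)}\qquad(z\in\Omega_j).\tag{5.3}$$

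Fix $p\in\mathcal P_j$ and freeze the other variables. For a function $g$ of $\omega(p)$ with mean $a$, put $\mathcal Q(g)=\mathbb E_p|g|^k-|a|^k$. For complex $a,b$ we have
$$|a+b|^k-|a|^k-k|a|^{k-2}\Re(\bar ab)\asymp|a|^{k-2}|b|^2+|b|^k,$$
and hence
$$\mathcal Q(g)\asymp\mathbb E_p\big[|a|^{k-2}|g-a|^2+|g-a|^k\big].\tag{5.4}$$
The function $z\mapsto\mathcal Q(\mathsf T_p(z)g)=\mathcal Q(a+z(J_pg-a))$ is convex. It vanishes at $0$, and at $1$ it is at most $\mathcal Q(g)$ by Jensen's inequality. By (5.4) it is at most $\mathcal Q(g)/2$ for $|z|\le z_0$. Therefore
$$\mathcal Q(\mathsf T_p(z)g)\le(1-\sigma_j/2)\,\mathcal Q(g)\qquad(z\in\Omega_j).$$

Normalise the weight so that $\mathbb E_pw=1$. Then $w\asymp1$ and $w=1+O(p^{-1/2})$. By (5.4) and the Cauchy–Schwarz inequality,
$$\mathbb E_p[w|g|^k]-\mathbb E_p|g|^k=\mathbb E_p\big[(w-1)(|g|^k-|a|^k)\big]\ll\big(p^{-1}\mathcal Q(g)\,\mathbb E_p|g|^k\big)^{1/2}.$$
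The same bound holds with $\mathsf T_p(z)g$ on the left, because this function has the same mean and a smaller $\mathcal Q$. It follows that
$$\mathbb E_p\big[w|\mathsf T_p(z)g|^k\big]-\mathbb E_p\big[w|g|^k\big]\le-\frac{\sigma_j}2\mathcal Q(g)+C\Big(\frac{\mathcal Q(g)\,\mathbb E_p|g|^k}p\Big)^{1/2}\le\frac{C'}{\sigma_jp}\,\mathbb E_p\big[w|g|^k\big].$$
Thus $\|\mathsf T_p(z)\|\le1+O(m_j/p)$, and (5.3) follows.

*Step 3: truncation.* Let $\Phi_j$ map the unit disc conformally onto the interior of $\Omega_j$, with $\Phi_j(0)=0$. Define $\zeta_j$ by $\Phi_j(\zeta_j)=1-\sigma_j$. A point $x\in[0,1-\sigma_j]$ is at distance at least $z_0(1-\sigma_j/2-x)$ from the boundary of $\Omega_j$. So the hyperbolic distance from $0$ to $1-\sigma_j$ is $O(\log m_j)$, and $1-|\zeta_j|\ge m_j^{-C}$.

Expand $\mathsf S_j(\Phi_j(\zeta))=\sum_n\zeta^nB_{j,n}$. By (5.3) and Cauchy's estimate, $\|B_{j,n}\|\le e^{O(m_j)}$. Let $C_1$ be a large constant, and put $d_j=m_j^{C_1}$ and $\Pi_j=\sum_{n\le d_j}\zeta_j^nB_{j,n}$. Then
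$$\|\Pi_j-S_j\|\le e^{-m_j^3},\qquad\|\Pi_j\|\le e^{O(m_j)}.$$
Define $\tilde h=(\prod_j\Pi_j)h$, the product being over the non-empty blocks. By (5.1),
$$\Big\|\tilde h-\prod_jS_jh\Big\|\le\sum_j\Big\|\prod_{i<j}\Pi_i\cdot(\Pi_j-S_j)\prod_{i>j}S_ih\Big\|\ll\|h\|\sum_je^{O(jm_j)-m_j^3}.$$
Together with (5.1), this gives $\|\tilde h-h\|^k\le\tau\|h\|^k$ once $m=m(k,A,\tau)$ is large.

It remains to bound the height. Since $\Phi_j(0)=0$, the operator $\Pi_j$ is a linear combination of the coefficients of $z^n$ in $\mathsf S_j(z)$ with $n\le d_j$. So every monomial of $\tilde h$ involves at most $d_j$ primes of $\mathcal P_j$, each with an exponent at most $m_j$ in absolute value. The height is therefore at most $y^K$, where $K=\sum_{j\ge1}d_jm_j2^{1-j}<\infty$. $\square$

## 6. Proof of (2.6)

We first show that, once $n$ is beyond the period, the mollified sum has a bounded spectral density.

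**Lemma 6.1.** *Let $v$ be smooth and supported in $[\log q+6\ell,\mathcal L]$, with $v^{(j)}\ll_j(Y/\mathcal L)^j$ for all $j\ge0$ and some $Y\ge1$. Write*
$$W\sum_n\frac{a(n)}{\sqrt n}v(\log n)\,\omega(n)=\sum_rb_r\,\omega(r).$$
*For every interval $I$ of length at least $1$, we have $\sum_{\log r\in I}|b_r|^2\ll Y^C|I|/\mathcal L$, with $C=C(\varepsilon)$.*

*Proof.* We may assume that $|I|=1$. Let $\varphi\ge\mathbf 1_I$ be a translate of a fixed smooth non-negative function of compact support. Let $\rho,\rho'$ be in the support of $W$, and write $\rho/\rho'=e/d$ in lowest terms, so that $de\le T^{2\delta}$. The solutions of $n\rho=n'\rho'$ are $n=dm$, $n'=em$. Therefore
$$\sum_r|b_r|^2\varphi(\log r)=\sum_{\rho,\rho'}\frac{W_\rho\overline{W_{\rho'}}}{\sqrt{de}}\sum_m\frac{a(dm)\overline{a(em)}}m\,v(\log dm)\,\overline{v(\log em)}\,\varphi(\log dm\rho).$$

The sequence $a(dm)\overline{a(em)}$ has period $q$ and mean value $\frac{\phi(q)}q\sum_\chi c_\chi^2\chi(d)\bar\chi(e)$. The smooth weight is supported on $m\ge qT^{4\delta}$. By Poisson summation, we may replace the sequence by its mean and the sum by an integral, with a total error $O(Y^C/T)$.

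Since $d$ and $e$ have no prime factor above $y$, expanding the Euler products gives
$$\frac{\phi(q)}q\sum_\chi c_\chi^2\,\frac{\chi(d)\bar\chi(e)}{\sqrt{de}}=\varpi\,\mathbb E\big[R\,\omega(\rho)\overline{\omega(\rho')}\big].$$
After the substitution $x=\log dm\rho$, the main term becomes
$$\varpi\int\varphi(x)\,\mathbb E\Big[R\,\Big|\sum_\rho W_\rho\,v(x-\log\rho)\,\omega(\rho)\Big|^2\Big]dx.$$
The inner sum equals $\frac1{2\pi}\int\widehat v(u)e^{iux}W^{(u)}du$, and $\widehat v(u)\ll_j\mathcal L(1+|u|\mathcal L/Y)^{-j}$. By Minkowski's inequality and Lemma 4.2, the expectation is $O(Y^C)$. As $\varpi\ll1/\mathcal L$, the lemma follows. $\square$

*Proof (of (2.6)).* The numerators occurring in $|D_uW|^2$ are at most $XT^{5\delta}$, so (2.3) applies. Lemma 6.1 with $Y=1+|u|$ gives $\int\psi^2|D_uW|^2\ll U(1+|u|)^C$. By Lemma 4.1 and Minkowski's inequality,
$$\int(\psi gW)^2dt\ll U/\mathcal L^2.\tag{6.1}$$

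Write $DW=\sum b_r\,\omega(r)$, where $T^{-\delta}\le r\le XT^{2\delta}$. Then
$$f=2\Re\Big(\psi e^{i\vartheta}\sum_rb_rr^{-it}\Big)+\psi gW.\tag{6.2}$$
By (2.2), the term indexed by $r$ has its spectrum within distance $1$ of $\pm\log(X/r)$, up to a negligible error. Since $|\log(X/r)|\le(3/4+\delta)\mathcal L$, the second bound in (2.6) follows from (6.1).

For the first bound, we may discard the $r$ with $|\log(X/r)|>\lambda+1$. By Plancherel's theorem and (2.3),
$$\int|G_{[0,\lambda]}|^2\ll U\sum_{|\log(X/r)|\le\lambda+1}|b_r|^2+\frac U{\mathcal L^2}.$$
When $\lambda\le\lambda_0$, these $b_r$ involve only $n\ge qT^{8\delta}$. They therefore agree with the coefficients in Lemma 6.1 for
$$v(x)=V\Big(\frac{x-\log X}\ell\Big)V\Big(\frac{\log q+7\ell-x}\ell\Big),$$
and that lemma gives the required bound. $\square$

We also check that $|f|\le U$. Lemma 4.1 and the Cauchy–Schwarz inequality give
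$$Z(t)\ll1+\sum_{n\le XT^{3\delta}}\frac{|a(n)|}{\sqrt n}\ll(XT^{3\delta}\mathcal L)^{1/2}.$$
Hence $f\ll T^{3/8+4\delta}=o(U)$.

## 7. Proof of (2.7)

We correlate $f$ with a test function whose fourth moment can be computed. Test functions modelled on a random Euler product play a similar role in Harper's lower bounds for character sums [12].

For each $\chi$ with $c_\chi\ne0$, apply Theorem 2.1 with $h=E_\chi$, $w=\pi_\chi|E_\chi|^{-8}$ and $k=8$. This gives polynomials $\tilde E_\chi$ of height at most $T^\delta$. Put $R'=\sum c_\chi^2|\tilde E_\chi-E_\chi|^2$. By convexity,
$$\mathbb E[(R'/R)^4]\le\sum_\chi\mathbb E\big[\pi_\chi|\tilde E_\chi/E_\chi-1|^8\big]\le\tau.\tag{7.1}$$
Since $\mathbb E[R^2]\ll\mathcal L^4$, the coefficients of $c_\chi\tilde E_\chi$ are $O(\mathcal L)$. Define
$$P=\sum_{m\in\mathcal M}\frac{\omega(m)}{\sqrt m}\sum_\chi c_\chi\varepsilon_\chi\chi(m)\tilde E_\chi,\qquad Q(t)=\psi(t)e^{i\vartheta(t)}P(t)W(t).$$

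**Lemma 7.1.** *We have $\int|Q|^4\ll U$ and $\Re\int f\overline Q\gg U$.*

*Proof.* Each $m\in\mathcal M$ has $O(1)$ prime factors. So an integer has $O(1)$ representations as $mm'$ with $m,m'\in\mathcal M$, and $\mathbb E|\sum_{m\in\mathcal M}z_m\omega(m)|^4\ll(\sum|z_m|^2)^2$ for any numbers $z_m$. Use this conditionally on $(\omega(p))_{p\le y}$, and then apply Lemma 4.3, (2.4) and (7.1):
$$\mathbb E|PW|^4\ll\mathbb E\big[(W^2R)^2(1+R'/R)^2\big]\ll1.$$
The numerators in $|PW|^4$ are at most $q^2T^{40\delta}$, so (2.3) gives the first assertion. This is the step that requires $U$ to exceed $q^2$.

For the second assertion, (6.2) gives
$$\int f\overline Q=\int\psi^2W^2D\overline P+\int\psi^2e^{-2i\vartheta}W^2\overline{DP}+\int\psi gW\,\overline Q.$$
The third term is $o(U)$ by (6.1). The second is negligible by (2.2), because $W^2DP$ is supported on $r\le XqT^{20\delta}=o(X^2)$. By (2.3), the first equals $\mathbb E[W^2D\overline P]\int\psi^2$ up to a negligible error.

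To evaluate this expectation, average first over the primes above $y$. Only the terms $n=dm$ of $D$ survive, where $m\in\mathcal M$ and $d$ has no prime factor above $y$. Since $W^2\overline{\tilde E_\chi}$ has height at most $T^{3\delta}$, only $d\le T^{3\delta}$ contribute, and for these $V(x_{dm})=1$. We may thus remove the weight $V$ and sum over all $d$, which gives
$$\mathbb E[W^2D\overline P]=\mathbb E\Big[W^2\sum_{m\in\mathcal M}\frac1m\Big(\sum_\chi c_\chi\varepsilon_\chi\chi(m)E_\chi\Big)\overline{\Big(\sum_\chi c_\chi\varepsilon_\chi\chi(m)\tilde E_\chi\Big)}\Big].$$
Write $\tilde E_\chi=E_\chi+(\tilde E_\chi-E_\chi)$. By Lemma 4.3 and the Cauchy–Schwarz inequality, the real part is at least
$$\Theta\,\mathbb E\Big[W^2R\Big(\frac12-2\sqrt{R'/R}\Big)\Big]\ge\Theta\Big(\frac38-4\tau^{1/8}\Big)\ge\frac\Theta4.$$
Here we used (2.4), (7.1) and the smallness of $\tau$. $\square$

*Proof (of (2.7)).* The polynomial $PW$ is supported on $qT^{13\delta}\le r\le qT^{18\delta}$. By (2.2), $\widehat Q$ is negligible outside $[0,\lambda_0-2\ell]$. On that interval the Fourier transform of $G^\flat$ equals $2\widehat f$. So Lemma 7.1 gives $|\int G^\flat\overline Q|\gg U$.

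For any $b>0$, Hölder's inequality then yields
$$U\ll b\int|Q|+\Big(\int|G^\flat|^2\Big)^{1/2}\Big(\int|Q|^4\Big)^{1/4}\operatorname{meas}\{|G^\flat|>b\}^{1/4}.$$
All three integrals are $O(U)$, by (2.6), Lemma 7.1 and the support of $Q$. Taking $b$ to be a small constant, we obtain (2.7) after enlarging $B$. $\square$

This completes the proofs of Theorems 2.2 and 1.1.

## 8. Proof of Theorem 1.2

Choose the signs $c_\chi$ independently and uniformly at random. Put $Z_\chi(t)=\varepsilon_\chi e^{i\vartheta(t)}L(1/2+it,\chi)$ and $\lambda=\log X\sim\mathcal L/2$. We bound from below both the number of zeros on the line and the number off it, and check that the two bounds add up to the total.

*The total number of zeros.* By the Littlewood–Offord inequality, $|a(1)|\ge1$ with probability $1-o(1)$. Since $|a(n)|\le q$, we then have $|F(s)/a(1)-1|\le1/2$ for $\Re s\ge3+2\log q$. Apply the argument principle to $\gamma(s)F(s)$, and bound the variation of $\arg F$ on the horizontal sides by Jensen's formula. This gives
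$$N(2T,F)-N(T,F)=\frac{\vartheta(2T)-\vartheta(T)}\pi+O(\mathcal L^2)\sim\frac{T\lambda}\pi.\tag{8.1}$$

*The local limit.* Let $t$ be uniform in $[T,2T]$ and independent of the signs, and put
$$f_T(z)=(N\mathcal L)^{-1/2}\sum_\chi c_\chi Z_\chi(t+z/\lambda).$$
Let $f_\infty$ be the Gaussian entire function that is real on $\mathbb R$ and has covariance $\sin(u-v)/(u-v)$ there. We claim that $f_T\to f_\infty$ in law, uniformly on compact sets.

The approximate functional equation and the mean value theorem for Dirichlet polynomials give the standard bound $\int_{T/2}^{3T}|L(\sigma+it,\chi)|^2dt\ll T\mathcal L$ for $|\sigma-1/2|\ll1/\mathcal L$. So $\mathbb E|f_T(z)|^2$ is locally bounded and the family is tight. It remains to treat finitely many real points.

Fix a small $\delta>0$. By Lemma 4.1 for a single character and the mean value theorem, $Z_\chi(t)$ differs from
$$Y_\chi(t)=2\Re\Big(\varepsilon_\chi e^{i\vartheta(t)}\sum_{n\le T^{1/2-\delta}}\chi(n)n^{-1/2-it}\Big)$$
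by a function of mean square $(O(\delta)+o(1))\mathcal L$. Since $\varepsilon_\chi^2$ is the conjugate of the normalised Gauss sum, for $q\nmid mn$ we have
$$\frac1N\sum_\chi\chi(m)\bar\chi(n)=\mathbf 1_{m\equiv\pm n\ (q)}+O(1/q),\qquad\frac1N\sum_\chi\varepsilon_\chi^2\chi(mn)\ll q^{-1/2}.$$

Expand $N^{-1}\sum_\chi Y_\chi(t+u/\lambda)Y_\chi(t+v/\lambda)$ using these formulae. The numbers $\log(m/n)$ are spaced by $\gg T^{-1+2\delta}$, and so are the numbers $\log mn$. Hence the terms containing $\chi(m)\bar\chi(n)$ with $m\ne n$ have mean square
$$\ll\mathcal L^2\sum_{\substack{d<e\le T\\ d\equiv\pm e\ (q)}}\frac1{de}+\frac{\mathcal L^4}{q^2}\ll\frac{\mathcal L^4}q,$$
where we used that $e>q/2$ in the sum. With $d_2$ the divisor function, the terms containing $\varepsilon_\chi^2\chi(mn)$ have mean square $\ll q^{-1}\sum_{n\le T}d_2(n)^2/n\ll\mathcal L^4/q$. Both bounds are $o(\mathcal L^2)$. Only the diagonal remains, and therefore, in probability,
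$$\frac1{N\mathcal L}\sum_\chi Y_\chi(t+u/\lambda)Y_\chi(t+v/\lambda)\longrightarrow\int_{2\delta}^1\cos((u-v)x)\,dx.$$
Moreover, $(N\mathcal L)^{-2}\sum_\chi Y_\chi^4$ has mean $\ll\mathcal L^2/N=o(1)$. We apply Lyapunov's central limit theorem conditionally on $t$, and then let $\delta\to0$. This proves the claim.

*Zeros of the limit.* The process $f_\infty$ is stationary, with spectral measure uniform on $[-1,1]$. By standard facts on Gaussian processes [6], it is ergodic, its real zeros are almost surely simple, and by Rice's formula they have density $1/(\pi\sqrt3)$.

Its complex zeros are studied by Feldheim [10]; we only need their total density. The function $\Upsilon(\eta)=\mathbb E\log|f_\infty(i\eta)|$ is even and convex. The mean number of zeros per unit length in the strip $|\Im z|<\eta$ is $\Upsilon'(\eta)/\pi$. As $f_\infty(i\eta)$ is Gaussian, $\Upsilon(\eta)=\frac12\log(\sinh(2\eta)/2\eta)+O(1)$. Hence $\Upsilon'(\eta)\to1$, and the total density is $1/\pi$.

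*Conclusion.* Let $\beta>0$. By the ergodic theorem, there are $\eta$ and $L$ such that, with probability greater than $1-\beta$, the rectangle $0<\Re z<L$, $|\Im z|<\eta$ contains

- at least $(1/\sqrt3-\beta)L/\pi$ simple real zeros of $f_\infty$, and
- at least $(1-1/\sqrt3-\beta)L/\pi$ non-real zeros of $f_\infty$.

By Hurwitz's theorem, this is an open condition on analytic functions that are real on $\mathbb R$. So for large $T$ it holds for $f_T$ with probability greater than $1-\beta$. By Markov's inequality, for all but a proportion $\sqrt\beta$ of the signs, it holds for all but a proportion $\sqrt\beta$ of the $t$.

Fix such signs and integrate over $t$. Each zero of $F$ is counted for a set of $t$ of measure at most $L/\lambda$. So between heights $T$ and $2T$, the function $F$ has at least $(1/\sqrt3-O(\sqrt\beta))T\lambda/\pi$ zeros on the critical line, and at least $(1-1/\sqrt3-O(\sqrt\beta))T\lambda/\pi$ zeros off it. Comparing with (8.1) and letting $\beta\to0$ proves the theorem. $\square$
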